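\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\OO}{\mathbb O}
\newcommand{\T}{\mathcal T}
\newcommand{\Tm}{\Theta_{\mathrm{mini}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\begin{document}

\title{Howe duality for $G_2\times F_4$}
\author{Claude}
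\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the Howe duality problem for theta lifts from $G_2$ to $F_4$ inside the split $p$-adic group $E_8$. Every big theta lift is non-zero and has finite length. It has a unique irreducible quotient if and only if the representation of $G_2$ lies outside an explicit family of Rallis--Schiffmann lifts, and outside this family the correspondence is one-to-one. The family contains infinitely many supercuspidal representations. Each of them lifts to a sum of two irreducible representations, while all other tempered representations have irreducible big theta lifts.
\end{abstract}
\maketitle

\section*{Introduction}

Let $F$ be a $p$-adic field, with $p$ arbitrary. Let $\OO$ be the split octonion algebra over $F$ and $J$ the exceptional Jordan algebra, and write $\OO^0$, $J^0$ for their trace zero subspaces. The split Lie algebra of type $E_8$ decomposes as
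\[
\mathfrak e=\mathfrak g_2\oplus\mathfrak f_4\oplus \OO^0\otimes J^0 .
\]
This gives a dual pair $G\times H$ in $E_8$, where $G=\mathrm{Aut}(\OO)$ has type $G_2$ and $H=\mathrm{Aut}(J)$ has type $F_4$. Let $\Pi$ be the minimal representation of $E_8$. The big theta lift of an irreducible representation $\pi$ of $G$ is the $H$-module
\[
\Theta(\pi)=(\Pi\otimes\pi^\vee)_G .
\]
Howe duality would assert that $\Theta(\pi)$ has a unique irreducible quotient $\theta(\pi)$, and that $\theta(\pi)$ determines $\pi$.

This pair is the see-saw partner of the pair $\SL_3\times E_6$ of Baki\'c, Gan and Savin \cite{BGS}, who prove Howe duality there for generic unitary representations of $\SL_3$. It is also the largest pair in which $G_2$ is matched with the automorphism group of a cubic Jordan algebra. Gan and Savin \cite{GS23} proved Howe duality for the smaller pairs, in $E_6$ and $E_7$. For $G_2\times F_4$, Magaard and Savin \cite{MS} computed a Jacquet module of $\Pi$, and Savin and Woodbury \cite{SW} proved functoriality for spherical representations. Analogues over finite fields and over $\mathbb R$ are studied in \cite{Ga} and \cite{LS}. The $p$-adic Howe duality problem has, to our knowledge, remained open, even for supercuspidal $\pi$.

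The answer differs from that for the smaller pairs. Call $\pi$ \emph{singular} if it is a subquotient of the Schwartz space $C_c(\OO^0)$ and does not have the cuspidal support of the trivial representation. Let $P$ be the Heisenberg parabolic subgroup of $G$ and $Q$ the other maximal parabolic subgroup. By the work of Rallis--Schiffmann \cite{RS} and Gan--Gurevich \cite{GG}, the singular representations are:
\begin{itemize}
\item the constituents of $\Ind_Q^G(\chi\circ\det)$, for $\chi\neq|\cdot|^{\pm5/2}$;
\item the Langlands quotients of $\Ind_P^G(\rho\,|\det|^{1/2})$, for $\rho$ a supercuspidal representation of $\mathrm{PGL}_2$;
\item an infinite family of supercuspidal representations.
\end{itemize}
None of them is generic, and only those in the last family are tempered.

\begin{mainthm}\label{A}
Let $\pi$ be an irreducible representation of $G$.
\begin{enumerate}[(i)]
\item $\Theta(\pi)$ is non-zero and has finite length.
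\item $\Theta(\pi)$ has a unique irreducible quotient $\theta(\pi)$ if and only if $\pi$ is not singular.
\item If $\pi$ and $\pi'$ are not singular and $\theta(\pi)\cong\theta(\pi')$, then $\pi\cong\pi'$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
Let $\pi$ be an irreducible tempered representation of $G$.
\begin{enumerate}[(i)]
\item If $\pi$ is not singular, then $\Theta(\pi)$ is irreducible. If, moreover, $\pi$ has a non-zero theta lift $\sigma$ to $\mathrm{PGSp}_6$, then $\Theta(\pi)$ is the Langlands quotient of the representation induced from $\sigma\otimes|\mathrm{sim}|$ on the Levi subgroup $\mathrm{GSp}_6$ of $H$.
\item If $\pi$ is singular, then $\Theta(\pi)$ is a direct sum of two irreducible representations.
\end{enumerate}
\end{mainthm}

In fact $\Theta(\pi)$ is irreducible for every non-singular $\pi$ whose cuspidal support avoids an explicit divisor; see Theorem \ref{T:irr}. Isolated failures of Howe duality, at non-tempered representations, are known for other exceptional pairs \cite{KS,BGS}. Here the failure occurs in families, and it reaches the supercuspidal spectrum.

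We do not use the period ping-pong of \cite{GS23,BGS}. The parabolic subgroup of $H$ of type $B_3$ has a character of its unipotent radical whose stabilizer is a second copy of $G_2$. The corresponding twisted Jacquet functor $D$ takes representations of $H$ back to representations of $G$. We construct an exact sequence
\[
0\to\mathcal I\to D(\Pi)\to C_c(G)\to0,
\]
in which $\mathcal I$ is built from $C_c(\OO^0)$. The quotient shows that $D$ nearly inverts the theta lift, and the submodule is the source of the exceptions. The main step is to show that no non-zero $G\times H$-submodule of $\Pi$ dies in $C_c(G)$.

Recovering $\pi$ from a Fourier coefficient of its lift is familiar from the classical stable range \cite{Li,GZ}. The use of a Fourier--Jacobi model for $F_4$ is taken from \cite{KS}, and that of higher theta lifts from \cite{APS}.

\subsection*{Overview}
Section \ref{S:prelim} collects the results that we quote. In Section \ref{S:descent} we compute $D(\Pi)$, and in Section \ref{S:cusp} we apply this to supercuspidal representations. Section \ref{S:jacquet} describes the lifts of induced representations. Non-cuspidal representations are treated in Section \ref{S:noncusp}, and singular ones in Section \ref{S:sing}. Appendix \ref{S:mini} concerns a classical correspondence which appears in the Jacquet modules.

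\subsection*{Notation and conventions}
Representations are smooth and complex, and algebraic groups are identified with their $F$-points. Parabolic induction $\Ind$ and Jacquet functors $r$ are normalized, while $\ind$ is unnormalized compact induction. ``Unique irreducible quotient'' means that the cosocle is irreducible. We put $\nu=|\cdot|$ and fix a non-trivial additive character $\psi$. A character of $F^\times$ is viewed as a character of $\GL_2$ through the determinant, and $\st$ is the Steinberg representation of $\GL_2$.

We work with the covariant right exact functor
\[
\T(V)=(\Pi\otimes V)_G
\]
and its derived functors $\T_i(V)=H_i(G,\Pi\otimes V)$. Thus $\Theta(\pi)=\T(\pi^\vee)$. The set of singular representations is stable under $\pi\mapsto\pi^\vee$.

\section{Some preliminaries}\label{S:prelim}

\subsection{The two groups}
Let $\alpha$ (short) and $\beta$ (long) be the simple roots of $G$, and $B$ the Borel subgroup. Write $P=MN$ and $Q=LU$. We identify $M$ and $L$ with $\GL_2$ so that the diagonal entries are $(2\alpha+\beta,\alpha+\beta)$ and $(\alpha+\beta,\alpha)$, respectively. A character of the torus is written $\chi=(\chi_1,\chi_2)$ in the coordinates of $M$. In the coordinates of $L$ it is $(\chi_1\chi_2,\chi_1)$. We abbreviate $I_R=\Ind_R^G$, and write $J_R$ for Langlands quotients. We use Mui\'c's description \cite{Mu} of the induced representations and the non-cuspidal discrete series of $G$, which is reproduced in \cite[\S3]{GS23}.

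The simple roots of $H$ are
\[
\alpha_1=e_2-e_3,\quad\alpha_2=e_3-e_4,\quad\alpha_3=e_4,\quad\alpha_4=\tfrac12(e_1-e_2-e_3-e_4).
\]
The fundamental weights are $\varpi_i$, with $\varpi_4=e_1$, and $W$ is the Weyl group. Let $Q_1=L_1N_1$ and $Q_2$ be the maximal parabolic subgroups obtained by removing $\alpha_4$ and $\alpha_3$. They stabilize a line and a plane in $J^0$, whose $H$-translates are called amber in \cite{MS}. We have $L_1\cong\GSpin_7$, and $Q_2$ maps onto $\GL_2$ with determinant $\varpi_3$. For a representation $\rho$ of $\GL_2$, put
\[
K_P(\rho)=\Ind_{Q_2}^H(\rho),\qquad K_Q(\rho)=\Ind_{Q_1}^H(\Tm(\rho)),
\]
where $\Tm$ is defined in Appendix \ref{S:mini}. We view $\chi$ as the character $\chi_2(\varpi_3)\cdot(\chi_1/\chi_2)(\varpi_4)$ of $Q_1\cap Q_2$, and put
\[
X(\chi)=\Ind_{L_1\cap Q_2}^{L_1}(\chi),\qquad K_B(\chi)=\Ind_{Q_1\cap Q_2}^H(\chi)=K_P(\chi_1\times\chi_2).
\]
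Then $K_B(\chi)$ is a quotient of the principal series with character $\lambda(\chi)=\chi\cdot|e_2-e_4|$. The values of $\lambda(\chi)$ on the positive coroots $\gamma^\vee$ are as follows, where $c$ runs over $\chi_1,\chi_2,\chi_1\chi_2$:
\begin{equation}\label{E:values}
\begin{aligned}
\gamma\text{ long}:&\quad \nu,\ \nu,\ \nu^2,\quad c\nu^{-1},\ c,\ c\nu;\\
\gamma\text{ short}:&\quad \chi_1/\chi_2,\ \chi_1\chi_2^2,\ \chi_1^2\chi_2,\quad c\nu^{-2},\ c,\ c\nu^2 .
\end{aligned}
\end{equation}

\subsection{The minimal representation}
The maximal torus of $H$ defines a relative root system of type $F_4$ in $\mathfrak e$. The long root spaces lie in $\mathfrak f_4$. Each short root space is the $G$-module $\OO$, and meets $\mathfrak f_4$ in $F\cdot1$.

The root $\alpha_4$ defines a parabolic subgroup $\mathcal Q=\mathcal{LN}$ of $E_8$ of type $D_7$, which meets $H$ in $Q_1$. The center $\mathcal Z$ of $\mathcal N$ has roots $e_1$ and $e_1\pm e_j$. It is a split quadratic space $V_G\perp V_H$, with $V_G=\OO^0$ and $V_H=\mathcal Z\cap H$. The quotient $\mathcal N/\mathcal Z=\OO\otimes\OO$ is a half-spin module. Here $G$ acts on the first factor, $L_1$ acts on the second by its spin representation, and $N_1/V_H=1\otimes\OO$.

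The representation $\Pi$ is unitary. We use the following properties; see \cite[Theorem 6.1]{MS} and \cite{GS05}.
\begin{itemize}
\item[(M1)] Let $Z'$ be a root subgroup of $E_8$ and $M'N'$ its Heisenberg parabolic, with $M'$ acting on $Z'$ by $\varpi$. There is an exact sequence
\[
0\to|\varpi|^5\otimes C_c(\Omega)\to\Pi_{Z'}\to|\varpi|^3\otimes\Pi(E_7)\ \oplus\ |\varpi|^5\to0 .
\]
Here $\Omega$ is the minimal orbit of characters of $N'$, on which $M'$ acts geometrically, and $\Pi(E_7)$ is the minimal representation of adjoint $E_7$. In the coordinates $F\oplus J\oplus J\oplus F$, the orbit $\Omega$ contains all points $(1,X,X^\#,N_J(X))$.
\item[(M2)] $\Pi_{Z',\psi}$ is an irreducible representation of the Heisenberg group $N'$.
\item[(M3)] For a non-trivial character $x$ of $\mathcal N$, the space $\Pi_{\mathcal N,x}$ is one-dimensional if $x$ is a pure spinor, and is zero otherwise. This is minimality combined with \cite{MW,Va}.
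\item[(M4)] $\Pi_{\mathcal N}$ has a twist of the minimal representation of $D_7$ as a summand. The latter is the theta lift of the trivial representation of $\SL_2$.
\end{itemize}

\subsection{Rallis--Schiffmann lifts}\label{subs:RS}
Let $\omega_1$ and $\omega_7$ be the Weil representations of $\Mp_2$ attached to the norm form on $F\cdot1$ and on $\OO^0$. Write $\omega_1=\omega^+\oplus\omega^-$ for the even and odd parts. For a genuine representation $\sigma$ of $\Mp_2$, put
\[
\vartheta(\sigma)=(\omega_7\otimes\sigma)_{\Mp_2},
\]
a representation of $\SO_7\supset G$. Let $\mathcal D$ be the set of genuine discrete series and even Weil representations. For $\sigma\in\mathcal D$, the representation $\vartheta(\sigma)$ of $\SO_7$ is irreducible, unitary and self-dual.

Let $E=F[t]/(t^2-d)$ be an \'etale quadratic algebra, and let $E_0$ be the split one. Put $n_{E_0}=3$, and $n_E=1$ if $E$ is a field. Characters of $N$ are binary cubic forms; let $\psi_E$ be one with cubic algebra $F\times E$. Let $\psi_{-d}$ be the character $t\mapsto\psi(-dt)$ of the upper unipotent subgroup $U_2\subset\Mp_2$. For a $G$-module $V$ and a genuine $\sigma$, put
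\[
w_E(V)=\dim V_{N,\psi_E},\qquad g_E(\sigma)=\dim(\sigma\otimes\psi_{-d})_{U_2}.
\]
If $\sigma$ is irreducible, then $g_E(\sigma)\leq1$, with equality for some $E$. Equality holds for $E_0$ alone precisely when $\sigma=\omega^\pm$.

Let $\mathcal S$ be the set of irreducible $G$-subquotients of $\omega_7=C_c(\OO^0)$. The following results are due to \cite{RS,GG} and, for $\omega^\pm$, to \cite{HMS,GGJ}.
\begin{itemize}
\item[(R1)] $\mathcal S$ consists of the constituents of $I_Q(\chi)$, for characters $\chi$, and of $\vartheta(\sigma)$, for supercuspidal $\sigma$. (The former account for the Jacquet module $(\omega_7)_{U_2}$.)
\item[(R2)] $I_Q(\chi)$ reduces only for $\chi=\nu^{\pm5/2}$, with constituents $1$ and $J_P(\st\,\nu^{3/2})$, and for $\chi=\mu\nu^{\pm1/2}$ with $\mu^2=1$. In the second case it is an extension of two representations $\vartheta(\sigma)$ with $\sigma\in\mathcal D$ non-cuspidal.
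\item[(R3)] If $\sigma\in\mathcal D$ and $\sigma\neq\omega^\pm$, then $\vartheta(\sigma)$ is irreducible under $G$. Suppose further that $\sigma$ is supercuspidal. Then $\vartheta(\sigma)$ is supercuspidal for $G$ if $g_{E_0}(\sigma)=0$. Otherwise it is $J_P(\rho\nu^{1/2})$, with $\rho$ a supercuspidal representation of $\mathrm{PGL}_2$, and every such $\rho$ occurs.
\item[(R4)] $\vartheta(\omega^+)=\pi_1\oplus\pi_r$ and $\vartheta(\omega^-)=\pi_\epsilon\oplus\pi_r$. Here $\pi_1$ is the spherical quotient of $I_P(\nu^{1/2})$, $\pi_r=J_P(\st\,\nu^{1/2})$, and $\pi_\epsilon$ is supercuspidal. The values of $w_{E_0}$ on $\pi_1,\pi_r,\pi_\epsilon$ are $1,2,1$.
\item[(R5)] $(\omega_7)_{N,\psi_E}$ consists of $n_E$ copies of the genuine Gelfand--Graev representation for $\psi_{-d}$. Hence $w_E(\vartheta(\sigma))=n_Eg_E(\sigma)$ for every $\sigma$. Also $w_E(I_Q(\chi))=n_E$.
\end{itemize}
Thus the singular representations are the members of $\mathcal S$ other than $1$ and $J_P(\st\,\nu^{3/2})$.

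\subsection{Aubert duality}
Let $\hat\sigma$ denote the Aubert dual \cite{Au} of an irreducible representation $\sigma$. We call $\sigma$ \emph{anti-tempered} or \emph{anti-discrete} if $\hat\sigma$ is tempered or a unitary discrete series.

Call an induced representation $\Ind_R(\sigma)$ \emph{extremal} if it has a unique irreducible quotient, which occurs with multiplicity one and is also the socle of $\Ind_{\bar R}(\sigma)$. In that case every non-zero map $\Ind_R(\sigma)\to\Ind_{\bar R}(\sigma)$ has irreducible image. Standard modules are extremal.

\begin{lemma}\label{L:aubert}
\begin{enumerate}[(i)]
\item If $\sigma$ is anti-tempered and $\eta$ is a strictly antidominant positive character, then $\Ind_R(\sigma\eta)$ is extremal. Every irreducible representation which is not anti-tempered is a quotient of such a module, with $R$ proper.
\item Let $\sigma$ be an anti-discrete representation of a Levi factor $M_R$ of $R$. The constituents of $r_R\Ind_R(\sigma)$ with unitary central character, counted with multiplicity, are the $w\sigma$ for $w\in N(M_R)/M_R$.
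\end{enumerate}
\end{lemma}
\begin{proof}
On Grothendieck groups, duality commutes with induction and interchanges $r_R$ with $r_{\bar R}$. The inducing datum of the standard module $\Ind_{\bar R}(\hat\sigma\eta)$ occurs once in its Jacquet module $r_R$, and it belongs to the Langlands quotient. So $\sigma\eta$ occurs once in $r_{\bar R}\Ind_R(\sigma\eta)$. By the two forms of Frobenius reciprocity, it occurs in $r_{\bar R}(\tau)$ for each irreducible quotient $\tau$ of $\Ind_R(\sigma\eta)$ and each irreducible submodule $\tau$ of $\Ind_{\bar R}(\sigma\eta)$. With the Langlands classification, this gives (i). Part (ii) is dual to the formula for the weak constant term in \cite[III.3]{Wa}.
\end{proof}

\section{A Fourier coefficient}\label{S:descent}

Let $\psi_1$ be the character of $N_1$ given by $1\in\OO$. Its stabilizer in $L_1$ is a copy $G'$ of $G$. For an $H$-module $V$, put $D(V)=V_{N_1,\psi_1}$. This is an exact functor to $G'$-modules, and we identify $G'$ with $G$.

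Let $Q^1=\SL_2\ltimes U\subset G$ be the stabilizer of a non-zero isotropic vector in $\OO^0$. The group $U$ has a three-dimensional Heisenberg quotient, through which it acts on $\omega_1$.

\begin{prop}\label{P:descent}
There is an exact sequence of $G\times G'$-modules
\[
0\to\ind_{Q^1}^G(\omega_1\otimes\omega_7)\to D(\Pi)\to C_c(G)\to0,
\]
where $G'$ acts on the first term through $\omega_7$.
\end{prop}
\begin{proof}
Let $\Pi(\mathcal Z)$ be the kernel of $\Pi\to\Pi_{\mathcal Z}$. We apply $D$ to these two pieces.

The module $\Pi_{\mathcal Z}$ is the space of compactly supported sections of a sheaf on the character group of $\mathcal N$. By (M3), away from $0$ it is a line bundle on the cone of pure spinors. Regard a character as an element $x\in\Hom(\OO,\OO)$, so that its restriction to $N_1$ is $x(1)$.

A pure spinor $x$ is annihilated by a maximal isotropic subspace of $V_G\perp V_H$. If this subspace contains a non-zero $v\in V_H$, then the image of $x$ lies in the kernel of Clifford multiplication by $v$. That kernel is totally isotropic, so $x(1)\neq1$. Otherwise the subspace is the graph of an anti-isometry $V_G\to V_H$, and $x$ intertwines the two Clifford multiplications. These $x$ form the dense open subset $\GSpin_7\subset\GL(\OO)$ of the cone, and those with $x(1)=1$ form $G$. The stabilizer of a point of this set in $G\times G'$ is perfect, so it acts trivially on the fiber. Hence $D(\Pi_{\mathcal Z})=C_c(G)$.

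Next let $z$ be a non-trivial character of $\mathcal Z$. After conjugating by $\mathcal L$, we may assume that $z$ is non-trivial on the root group of $e_1+e_2$, and trivial on the $12$-dimensional space with roots $e_1$, $e_1\pm e_3$, $e_1\pm e_4$. By (M2), the coinvariants of $\Pi$ for these subgroups form the irreducible representation of the Heisenberg group with roots $\frac12(e_1+e_2\pm e_3\pm e_4)$ and $e_1+e_2$. The remaining root groups of $\mathcal N$ commute with this action, so they act by characters. These characters are fixed by the coroot of $e_1-e_2$, and are therefore trivial.

It follows that $\Pi_{\mathcal Z,z}\neq0$ only for isotropic $z$. In that case it is the Heisenberg representation attached to the quotient of $\mathcal N/\mathcal Z$ by the kernel of Clifford multiplication by $z$.

Taking $V_H$-coinvariants restricts $z$ to the non-zero isotropic vectors in $V_G$, that is, to $G/Q^1$. For such $z$ the symplectic space is $V_4\otimes\OO$, where $V_4=\OO/z\OO$ is symplectic and $\OO$ is quadratic. The image $\bar1\in V_4$ of $1$ is non-zero, and $Q^1$ maps onto its stabilizer in $\Sp(V_4)$. The group $N_1$ acts through the isotropic subspace $\bar1\otimes\OO$. In the mixed model, the $\psi_1$-coinvariants are the Weil representation $\omega_1\otimes\omega_7$ attached to $(\bar1^\perp/\bar1)\otimes\OO$. The group $U$ acts on it through the Heisenberg group of $(\bar1^\perp/\bar1)\otimes1$. This identifies $D(\Pi(\mathcal Z))$ with the first term.
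\end{proof}

For a $G$-module $V$, let $\FJ(V)=(\omega_1\otimes V)_U$, a genuine representation of $\Mp_2$.

\begin{cor}\label{C:descent}
There is an exact sequence, natural in $V$,
\[
0\to\vartheta(\FJ(V))\to D\T(V)\to V\to0 .
\]
In particular, $\T$ kills no non-zero module or morphism, and the irreducible subquotients of the first term lie in $\mathcal S$. Moreover $g_E(\FJ(V))=w_E(V)$, so that
\begin{equation}\label{E:count}
w_E(D\T(V))=(1+n_E)\,w_E(V).
\end{equation}
\end{cor}
\begin{proof}
The sequence follows from the proposition, because $C_c(G)\otimes V$ has no higher homology.

Realize $\omega_1\otimes\psi_{-d}$ on functions of $y\in F$. The root group of $\alpha$ acts by translation, and $N$ acts at the point $y$ by a character. This character is trivial on the root group of $3\alpha+\beta$, and its $\beta$-component is $y^2-d$. So the corresponding binary cubic form has roots $\infty$ and $\pm\sqrt d$. Thus $\omega_1\otimes\psi_{-d}$ is compactly induced from a character of $N$ of type $F\times E$, which gives $g_E(\FJ(V))=w_E(V)$. Now \eqref{E:count} follows from (R5).
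\end{proof}

The next lemma will be used in Section \ref{S:sing}. We let $L_1$ act on $\vartheta(\sigma)$ through its adjoint group $\SO_7$.

\begin{lemma}\label{L:DInd}
Let $\sigma\in\mathcal D$, and let $\Sigma$ be a twist of $\vartheta(\sigma)$ by a character of $L_1$. Then $D(\Ind_{Q_1}^H\Sigma)$ contains $\vartheta(\sigma)|_G$. The quotient is zero if $g_{E_0}(\sigma)=0$, and is some $I_Q(\chi)$ otherwise. Hence
\begin{equation}\label{E:countInd}
w_E(D(\Ind_{Q_1}^H\Sigma))=n_E\,(g_E(\sigma)+g_{E_0}(\sigma)).
\end{equation}
\end{lemma}
\begin{proof}
A short root $\gamma$ defines a conjugate of $Q_1$, whose unipotent radical $N_\gamma$ has the roots pairing positively with $\gamma$. The five $Q_1$-orbits on $H/Q_1$ correspond to $(\gamma,e_1)=1,\frac12,0,-\frac12,-1$. The image of $N_1\cap N_\gamma$ in $N_1/V_H=\OO$ has dimension $8,4,4,1,0$, and is isotropic except in the first case. Only points at which $\psi_1$ is trivial on this image can contribute. Since $\OO^0$ has no four-dimensional isotropic subspace, the first three orbits contribute nothing. The open orbit contributes $\Sigma|_{G'}$.

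In the fourth orbit, the contributing $N_1$-orbits are indexed by the isotropic lines in $\OO^0$, that is, by $G'/Q$. The fiber is the space of coinvariants of $\vartheta(\sigma)$ for a non-trivial character of the Siegel unipotent radical of $\SO_7$. The anisotropic kernel of $\OO^0$ represents $-1$. The mixed model therefore shows that the same coinvariants of $\omega_7$ form the Gelfand--Graev representation for $\psi_{-1}$ (compare \cite{GZ}). So the fiber has dimension $g_{E_0}(\sigma)$. The formula follows from (R5).
\end{proof}

\section{Lifts of supercuspidal representations}\label{S:cusp}

\begin{thm}\label{T:faithful}
Every non-zero $G\times H$-submodule of $\Pi$ has non-zero image under $\Pi\to D(\Pi)\to C_c(G)$.
\end{thm}
\begin{proof}
Let $V$ be a submodule with image zero.

\emph{Step 1.} The section defined by $v\in V$ vanishes on $G\subset\Hom(\OO,\OO)$. Since $V$ is $L_1$-stable, it vanishes on $\GSpin_7$. By smoothness and density, it vanishes at every pure spinor. Thus $\mathcal N$ acts trivially on the image of $V$ in $\Pi_{\mathcal Z}$. So $V$ is killed by every $\mathcal Z$-invariant functional which transforms by a non-trivial character under some subgroup of $\mathcal N$.

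\emph{Step 2.} Apply (M1) to the root $e_1+e_2$. We choose the coordinates $(a,b,c,d)$ so that $a$ belongs to $\alpha_1$ and $d$ belongs to $e_1+e_3$. The entries of $b$ and $c$ that we need belong to the following roots:
\[
\begin{array}{c|c|c|c|c|c}
b_{11},\,b_{22}&b_{33}&b_{12}&b_{23},\,b_{31}&c_{11},\,c_{22}&c_{12}\\ \hline
e_2\pm e_4&e_1-e_3&e_2&\frac12(e_1+e_2-e_3\mp e_4)&e_1\mp e_4&e_1
\end{array}
\]
Take $x_1,x_2,x_3\in\OO$ with $x_1,x_2\neq0$ and $x_1x_2=0$, so that $x_1$ and $x_2$ have norm zero. Put
\[
X=\begin{pmatrix}0&x_3&\bar x_2\\ \bar x_3&0&x_1\\ x_2&\bar x_1&0\end{pmatrix},\qquad y=(1,X,X^\#,N_J(X))\in\Omega .
\]
Then $N_J(X)=0$, and the upper left $2\times2$ block of $X^\#$ vanishes. So $y$ is trivial on the root groups of $e_1$, $e_1\pm e_3$ and $e_1\pm e_4$. It follows that $y$ is fixed by the root group of $e_1-e_2$. Hence evaluation at $y$ is a $\mathcal Z$-invariant functional on $\Pi$. As $x_1\neq0$, the character $y$ is non-trivial on a root group of $\mathcal N$. By Step 1, evaluation at $y$ kills $V$.

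Now let $Z'$ be the root group of $\alpha_1$. By (M2), $\Pi_{Z',\psi}$ has a Schr\"odinger model $C_c(F\oplus J)$, attached to the Lagrangian formed by $e_1+e_2$ and the roots of $b$. Evaluation at $y$ is a non-zero multiple of evaluation at $(0,X)$, since both transform by the same character of this Lagrangian.

Write $J=J^G\oplus(\OO^0)^3$. The subspace $V_{Z',\psi}$ is stable under the Heisenberg subgroup of $H$ with center $Z'$. Therefore
\[
V_{Z',\psi}=C_c(F\oplus J^G)\otimes V',\qquad V'\subset C_c((\OO^0)^3).
\]
As in \cite[\S4]{KS}, the space $C_c((\OO^0)^3)$ is the Weil representation of $\mathrm O(\OO^0)\times\Mp_6$, and $V'$ is a $G\times\Mp_6$-submodule. In particular $V'$ is stable under $\GL_3$. Call a plane in $\OO^0$ \emph{special} if it is spanned by the trace zero parts of two elements with product zero. We have shown that $V'$ vanishes at every basis of every three-dimensional space containing a special plane.

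\emph{Step 3.} Let $V_2\subset\OO^0$ be the two-dimensional nil-subalgebra stabilized by $P$, and let $V_2^\perp\subset\OO^0$ be its orthogonal complement. We claim that every complement $C$ of $V_2$ in $V_2^\perp$ contains a special plane.

There is an $M$-stable subalgebra $A\cong M_2(F)$ of $\OO$ with $V_2^\perp=A^0\oplus V_2$, and left multiplication maps $A$ onto $\End(V_2)$. Complements are graphs of elements of $\Hom(A^0,V_2)$. As an $M$-module, this space is the sum of two irreducible modules, of dimensions $4$ and $2$. The group $N$ acts on it by translation by the first summand. The second summand consists of the maps $b\mapsto bn$, for $n\in V_2$.

So we may assume that $C=\{b+bn:b\in A^0\}$. Choose a non-zero nilpotent $e\in A$ with $en=0$, and a non-zero idempotent $f\in A$ with $ef=0$. Put $h=f-\frac12$. Then $hn$ is a multiple of $n$, so $e(f+hn)=0$. The trace zero parts $e$ and $h+hn$ lie in $C$, which proves the claim.

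Bases of complements are dense in $(V_2^\perp)^3$. Hence $V'$ vanishes on $(V_2^\perp)^3$.

\emph{Step 4.} Let $V_6$ be the symplectic space of $\Mp_6$. A partial Fourier transform along $V_2^3$ gives the mixed model
\[
C_c(V_6\oplus V_6)\otimes C_c((A^0)^3),
\]
in which $\Mp_6$ acts linearly on the variables $(u_1,u_2)\in V_6\oplus V_6$. The center $Z$ of $N$ acts by multiplication by $\psi(t\langle u_1,u_2\rangle)$.

Step 3 says that $V'$ vanishes whenever $u_1,u_2$ lie in a certain Lagrangian. Since $V'$ is $\Mp_6$-stable, it vanishes whenever $\langle u_1,u_2\rangle=0$. By exactness of coinvariants, $V'_Z=0$.

The center of $U$ is two-dimensional, and each of its lines is conjugate to $Z$. Each character of this center is trivial on some line. So all twisted coinvariants of $V'$ for the center of $U$ vanish, and $V'=0$.

Thus $V_{Z',\psi}=0$. The torus of $H$ permutes the non-trivial characters of $Z'$ transitively, so $Z'$ acts trivially on $V$. By the Howe--Moore theorem, $V=0$.
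\end{proof}

\begin{cor}\label{C:cusp}
Let $\pi$ be supercuspidal, and suppose that it has finite multiplicity $m$ in $D\T(\pi)$. Then $\T(\pi)$ is a direct sum of at most $m$ irreducible unitary representations. In particular, $\T(\pi)$ is irreducible if $\pi$ is not singular.
\end{cor}
\begin{proof}
The module $\pi^\vee\otimes\T(\pi)$ is a direct summand of $\Pi$, so $\T(\pi)$ is unitary. The map $D\T(\pi)\to\pi$ gives an $H$-map $\iota$ from $\T(\pi)$ to the representation $\Gamma$ smoothly induced from $\pi\otimes\psi_1$ on $G'N_1$. By Theorem \ref{T:faithful}, $\iota$ is injective.

The space $\Hom_H(\T(\pi),\Gamma)$ has dimension $m$. Composing with $\iota$, we see that the Bernstein center acts on $\T(\pi)$ through a finite-dimensional quotient. So finitely generated submodules have finite length, and unitarity implies that $\T(\pi)$ is semisimple. Each summand contributes to $\Hom_H(\T(\pi),\Gamma)$, so there are at most $m$ of them. If $\pi\notin\mathcal S$, then $m=1$ by Corollary \ref{C:descent}.
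\end{proof}

\section{Jacquet functors for $G_2$}\label{S:jacquet}

\begin{prop}\label{P:jacquet}
Let $\rho$ be a representation of $\GL_2$ of finite length. The following isomorphisms are natural in $\rho$.
\begin{enumerate}[(i)]
\item Suppose that no constituent of $\rho$ has $\nu^{-3}$ as its central character or in its cuspidal support. Then $\T(I_P(\rho))=K_P(\rho)$, and $\T_i(I_P(\rho))=0$ for $i>0$.
\item Suppose that no non-cuspidal constituent of $\rho$ has central character $\nu^{-7}$ or $\nu^{-10}$, and that the Jacquet module of $\rho$ contains no character $\nu^{-3}\otimes\mu$. Then $\T(I_Q(\rho))=K_Q(\rho)$. If $\rho$ is supercuspidal or a character, then $\T_i(I_Q(\rho))=0$ for $i>0$.
\end{enumerate}
\end{prop}
\begin{proof}
By Shapiro's lemma, $\T_i(I_R(\rho))=H_i(\GL_2,r_R(\Pi)\otimes\rho)$ for $R=P,Q$.

(i) Apply (M1) to the center of $N$. By \cite[\S7]{MS}, the points of $\Omega$ which are trivial on $N$ are the non-zero maps $F^2\to J^0$ with amber image. Since $\delta_P^{1/2}=\nu^{3/2}$, the module $r_P(\Pi)$ has the following pieces, from top to bottom:
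\begin{itemize}
\item $\nu^{3/2}\otimes\Pi(E_7)\oplus\nu^{7/2}$;
\item the functions on maps of rank one, twisted by $\nu^{7/2}$. This is induced from a module for the torus of $M$ on which $\mathrm{diag}(t,1)$ acts by $|t|^3$;
\item the functions on maps of rank two, twisted by $\nu^{7/2}$. Since $\delta_{Q_2}^{1/2}=|\varpi_3|^{7/2}$, this is $\Ind_{Q_2}^H(C_c(\GL_2))$.
\end{itemize}
Under the hypothesis, the first two pieces contribute no homology. The third gives $K_P(\rho)$ in degree zero, and nothing else.

(ii) We use the filtration of $\Pi$ for the parabolic subgroup of type $A_1\times E_6$, given in \cite[\S3]{BGS}. It describes the coinvariants for the center of $U$. The rest of $U$ is formed by $1\in J$ in degree two and by $F^2\otimes1\subset F^2\otimes J$ in degree one. Taking coinvariants, we get three pieces of $r_Q(\Pi)$.

The top piece has no supercuspidal $L$-subquotient. The center of $L$ acts on its constituents by $\nu^7$ or $\nu^{10}$. These are the characters $\nu^9$ and $\nu^{12}$ of \cite[Theorem 3.1]{BGS}, renormalized with $\delta_Q=\nu^5$.

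The middle piece consists of sections of a line bundle over the tensors $v\otimes z$, where $v\neq0$ and $z$ spans an amber line. It is therefore induced from the Borel subgroup of $L$. If $v$ has weight $-\alpha$, then the root group of $\beta$ acts trivially on the fiber. So the fiber is a quotient of the term $|\varpi|^3\otimes\Pi(E_7)$ in (M1). The element $\mathrm{diag}(t,1)\in L$ is central in $M$, and hence acts on the inducing module by $|t|^3$ after normalization.

Under the hypothesis, these two pieces contribute no homology.

The bottom piece lives on the rank one elements $z\in J^0$. These form one $H$-orbit, and $Q_1$ stabilizes the line through one of them. Before taking coinvariants in degree one, the fiber at $z$ is the Weil representation attached to $F^2\otimes X_{10}$. Here $X_{10}$ is $J$ modulo the radical of the bilinear form $(\cdot,\cdot,z)$. The image of $1$ in $X_{10}$ is non-zero because $1\times z=-z$, and it is isotropic because $z$ has trace zero.

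The coinvariants are thus the Weil representation attached to $F^2\otimes(1^\perp/1)$. The group $N_1$ acts on it trivially. The group $L_1$ acts on $1^\perp/1$ by the dual of its representation on $N_1/V_H$. So the bottom piece is $\Ind_{Q_1}^H(\mathcal W\otimes\mu(\varpi_4))$, with $\mathcal W$ as in Appendix \ref{S:mini} and $\mu$ a fixed character.

To determine $\mu$, compute $\T(I_B(\chi))$ in both ways, for unramified $\chi$ in general position. We find $w\in W$ such that $w\lambda(\chi)=\lambda(\chi)\mu(\varpi_4)$ for a Zariski dense set of $\chi$. Then $w$ fixes $\varpi_3$ and $\varpi_4$, so it lies in the group generated by the reflections in $\alpha_1$ and $\alpha_2$. This group fixes $\alpha_4^\vee$, and hence $\mu=1$. The vanishing statement follows from \S\ref{subs:GSO}.
\end{proof}

\section{Lifts of non-cuspidal representations}\label{S:noncusp}

We say that $\pi$ is on the \emph{boundary} if its cuspidal support is of one of two kinds: $(M,\rho)$, where $\rho$ has central character $\nu^{\pm3}$; or a character $\chi$ of the torus such that one of $\chi_1,\chi_2,\chi_1\chi_2$ equals $\nu^{\pm3}$. The only tempered representation on the boundary is the Steinberg representation $\St$.

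\begin{lemma}\label{L:exact}
If $\pi$ is not on the boundary, then $\T_i(\pi)=0$ for $i>0$. If, in addition, $\pi$ is not supercuspidal, then $\T(\pi)$ has finite length.
\end{lemma}
\begin{proof}
Supercuspidal representations are projective. Otherwise, embed $\pi$ in a representation $I$ induced from a cuspidal one. By Proposition \ref{P:jacquet}, $\T_i(I)=0$ for $i>0$, so $\T_i(\pi)\cong\T_{i+1}(I/\pi)$. Since $\T_i=0$ for $i>2$, descending induction on $i$ proves the vanishing. Then $\T(\pi)\subset\T(I)$ has finite length.
\end{proof}

\subsection{Some extremal modules}

\begin{lemma}\label{L:extremal}
The following modules are extremal.
\begin{enumerate}[(a)]
\item $K_B(\chi)$, where $\chi$ is dominant and on the boundary with $\chi_2\neq\nu$, or where $\chi=(\mu\nu,\mu)$ with $\mu$ of order three; and also $K_P(\nu^{3/2})$.
\item $K_P(\rho\nu^s)$, where $\rho$ is a unitary discrete series and $s\in\{\frac32,\frac52,\frac72\}$.
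\item $K_Q(\rho\nu^s)$, where $\rho=\st$ and $s>2$, or where $\rho$ is unitary supercuspidal and $s>0$.
\end{enumerate}
The tempered part of the Langlands datum of the quotient is induced from a discrete series of a Levi subgroup of semisimple rank $0$, $1$ and $2$, respectively. In case (b) the quotient determines $(\rho,s)$.
\end{lemma}
\begin{proof}
In each case we write the inducing representation as a Langlands quotient. Our module is then a quotient of some $\Ind_R(\delta)$ with $\delta$ essentially square-integrable, and the opposite module embeds in $\Ind_{\bar R}(\delta)$. So it suffices to turn $\Ind_R(\delta)$ into a standard module by crossing walls at which the rank one induced representation is irreducible. We record real exponents by their values on $\alpha_1^\vee,\dots,\alpha_4^\vee$.

(b) Here $\delta$ lives on the Levi subgroup of $\alpha_4$, and has exponent $(1,1,s-2,0)$. This is dominant for $s>2$. For $s=\frac32$, consider the Levi subgroup of $\{\alpha_3,\alpha_4\}$. There we induce from $\rho$ and a character at distance $\frac12$. The result is irreducible, as it is for $\GL_3$. Interchanging the two factors gives a standard module induced from the Levi subgroup of $\alpha_3$, with exponent $(1,\frac12,0,\frac12)$. Uniqueness of Langlands data gives the last assertion.

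(a) The same interchange applies to $K_P(\nu^{3/2})$. It exhibits this module as a quotient of the principal series with dominant exponent $(1,0,1,0)$.

If $\chi=(\nu^3,1)$, then $X(\chi)$ is irreducible and spherical, by Proposition \ref{P:mini}. So $K_B(\chi)$ is a quotient of the principal series with dominant exponent $3e_1+e_2+e_3$.

In the remaining cases, none of $\chi_1,\chi_2,\chi_1\chi_2$ equals $1$ or $\nu$. By \eqref{E:values}, $\lambda(\chi)$ does not take the value $\nu^{-1}$ on a positive coroot. Hence it can be made dominant by invertible intertwining operators.

It remains to see that the tempered part is irreducible. The real part of $\chi$ is neither $(0,0)$ nor $(1,1)$. By \eqref{E:values}, the roots orthogonal to the real exponent therefore contain no subsystem of type $B_2$. The corresponding Levi subgroup has type $A$ and connected center, so its unitary principal series are irreducible.

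(c) By Proposition \ref{P:mini}, $\delta$ lives on the Levi subgroup of $\{\alpha_1,\alpha_3\}$, and has exponent $se_1+e_2+e_3$. This is dominant for $s>2$. For $s>0$, the only other positive roots on which it can be non-positive are $\frac12(e_1-e_2-e_3\pm e_4)$, $e_1-e_2$ and $e_1-e_3$. These give two walls, with Levi subgroups of type $A_1\times A_2$. When $\rho$ is supercuspidal, the induced representations there are irreducible, as they are for $\GL_2\times\GL_1\subset\GL_3$.
\end{proof}

\subsection{Unitary induction}

\begin{lemma}\label{L:unitary}
Let $\rho$ be an anti-discrete representation of the Levi factor of $R\in\{B,P,Q\}$, which is supercuspidal if $R=Q$. Then $\T(\pi)$ is irreducible for every irreducible summand $\pi$ of $I_R(\rho)$.
\end{lemma}
\begin{proof}
Write $K_R=\Ind_{R'}^H\circ\kappa$, where $\kappa$ is inflation or $\Tm$. The representation $\kappa(\rho)$ is irreducible, unitary and anti-discrete; for $R=Q$ this is Proposition \ref{P:mini}. The relative Weyl groups of $R$ and $R'$ agree, and have orders $12$, $2$ and $2$. The stabilizers of $\rho$ and $\kappa(\rho)$ have the same order $n$.

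Let $Y$ be the direct summand of $r_R(I_R(\rho))$ formed by the constituents isomorphic to $\rho$. By Lemma \ref{L:aubert}(ii), it has length $n$. Every submodule of $\kappa(Y)$ comes from a submodule of $Y$. This is clear for inflation. If $R=Q$, then $n\leq2$, and either $Y$ is semisimple or the centers act non-semisimply on both $Y$ and $\kappa(Y)$.

Apply $\T$ to the canonical map $I_R(\rho)\to I_R(Y)$. By Frobenius reciprocity, we get a map $r_{R'}(K_R(\rho))\to\kappa(Y)$. Let $\kappa(Y_1)$ be its image. Then $\T$ kills the map $I_R(\rho)\to I_R(Y/Y_1)$. By Corollary \ref{C:descent} this map is zero, so $Y_1=Y$.

Now $\kappa(\rho)$ occurs only $n$ times in $r_{R'}(K_R(\rho))$. So every map from this module to $\kappa(\rho)$ factors through $\kappa(Y)$, and
\[
\dim\End_H(K_R(\rho))=\dim\Hom(Y,\rho)=\dim\End_G(I_R(\rho)).
\]
Hence the injection of endomorphism algebras given by $\T$ is an isomorphism. Both modules are unitary, hence semisimple, and the lemma follows.
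\end{proof}

\subsection{Irreducibility}

\begin{thm}\label{T:irr}
If $\pi$ is neither singular nor on the boundary, or if $\pi=\St$, then $\T(\pi)$ is irreducible.
\end{thm}
\begin{proof}
Assume first that $\pi\neq\St$. By Corollary \ref{C:cusp}, we may assume that $\pi$ is not supercuspidal.

Suppose that $\pi$ is the image of a map $I_R(\rho)\to I_{\bar R}(\rho)\cong I_R(\rho^\vee)$, with $\rho$ irreducible. If $R=Q$, suppose that $\rho$ is supercuspidal or a full principal series. By Lemma \ref{L:exact} and Proposition \ref{P:jacquet} (use part (i) for principal series), $\T(\pi)$ is the image of a non-zero map $K_R(\rho)\to K_R(\rho^\vee)$. Conjugation by the longest element of $W$ identifies the target with the module opposite to $K_R(\rho)$. Hence
\begin{equation}\label{E:principle}
\T(\pi)\text{ is irreducible if }K_R(\rho)\text{ is extremal.}
\end{equation}

If $\pi$ is not anti-tempered, take $I_R(\rho)$ as in Lemma \ref{L:aubert}(i). If $R=Q$, then $\rho$ is not a character, since $\pi\notin\mathcal S$. So $K_R(\rho)$ is again of the form in Lemma \ref{L:aubert}(i). For $R=B,P$ this holds because the trivial representation of $\SL_3$ is anti-discrete, and for $R=Q$ it is Proposition \ref{P:mini}. Thus \eqref{E:principle} applies.

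If $\pi$ is anti-tempered but not anti-discrete, then Lemma \ref{L:unitary} applies.

It remains to consider the duals of the non-cuspidal discrete series. By Mui\'c's list, these are:
\begin{itemize}
\item the trivial representation, constituents of $I_Q(\mu\nu^{1/2})$ with $\mu^2=1$, and $J_P(\rho\nu^{1/2})$ with $\rho$ a supercuspidal representation of $\mathrm{PGL}_2$;
\item certain $J_Q(\rho\nu^s)$, with $\rho$ supercuspidal and $s\in\{\frac12,1\}$;
\item the Langlands quotient of $I_B(\mu\nu,\mu)$, with $\mu$ of order three.
\end{itemize}
The first group lies in $\mathcal S$. The other two are covered by \eqref{E:principle} and Lemma \ref{L:extremal}.

Finally, let $\pi=\St$ and $\chi=(\nu^2,\nu)$. The dual of the Solomon--Tits complex is
\[
0\to\St\to I_B(\chi)\to I_P(\nu^{3/2})\oplus I_Q(\nu^{5/2})\to1\to0 .
\]
The two middle terms are $\T$-acyclic by Proposition \ref{P:jacquet}. So the kernel of $\T(\St)\to K_B(\chi)$ is $H_2(G,\Pi)$.

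Computed on the building, $H_2(G,\Pi)$ is the space of Iwahori-fixed vectors in $\Pi$ on which the Hecke algebra of $G$ acts by the sign character. These vectors generate a $G\times H$-submodule which is $\St$-isotypic under $G$. Its image in $C_c(G)$ is zero, because $\St$ is not supercuspidal. By Theorem \ref{T:faithful}, the submodule is zero. Hence $\T(\St)$ embeds in $K_B(\chi)$.

On the other hand, $\St$ is a quotient of $I_Q(\st\,\nu^{-5/2})$. The Jacquet module of $\st\,\nu^{-5/2}$ is $\nu^{-2}\otimes\nu^{-3}$, so Proposition \ref{P:jacquet}(ii) applies. Thus $\T(\St)$ is a quotient of $K_Q(\st\,\nu^{-5/2})$, and hence of $K_Q(\nu^{-3}\times\nu^{-2})=K_B(\chi^{-1})$. This last module is extremal by Lemma \ref{L:aubert}(i), and its opposite is $K_B(\chi)$. So $\T(\St)$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(i)]
Irreducibility is contained in Theorem \ref{T:irr}. The lift $\sigma$ is tempered, by \cite[Theorem 1.3]{GS23}. Apply (M1) to the highest root of $H$. The Heisenberg parabolic subgroup of $H$ has $\delta^{1/2}=|\mathrm{sim}|^4$, so the Jacquet module of $\Theta(\pi)$ has the quotient $\sigma\otimes|\mathrm{sim}|^{-1}$. Hence $\Theta(\pi)$ is the irreducible submodule of $\Ind(\sigma\otimes|\mathrm{sim}|^{-1})$, which is the stated Langlands quotient.
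\end{proof}

\subsection{The boundary}

\begin{prop}\label{P:howe}
If $\pi$ is not singular, then $\T(\pi)$ has finite length and a unique irreducible quotient. This quotient determines $\pi$ among the non-singular representations.
\end{prop}
\begin{proof}
By Theorem \ref{T:irr}, for the first assertion we may assume that $\pi$ is on the boundary and is not tempered. By the Langlands classification, $\pi$ is one of the following:
\begin{enumerate}[(a)]
\item the Langlands quotient of $I_B(\chi)$, with $\chi$ dominant;
\item $J_P(\rho\nu^s)$, with $\rho$ a unitary discrete series and $s\in\{\frac32,\frac52,\frac72\}$;
\item $J_Q(\st\,\nu^s)$, with $s\in\{\frac52,\frac72\}$.
\end{enumerate}
If $\chi_2=\nu$ in case (a), then $\pi\in\mathcal S$. So $\pi$ is trivial, and is a quotient of $I_P(\nu^{3/2})$. In every case, Proposition \ref{P:jacquet} shows that $\T(\pi)$ is a non-zero quotient of a module in Lemma \ref{L:extremal}. This proves the first assertion.

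Now suppose that $\T(\pi)$ and $\T(\pi')$ have the same quotient $\tau$. If Theorem \ref{T:irr} applies to $\pi$, then $\tau=\T(\pi)$ and $\pi\notin\mathcal S$. So $\pi$ is a quotient of $D(\tau)$, and hence of $D\T(\pi')$. By Corollary \ref{C:descent}, $\pi\cong\pi'$.

We may therefore assume that both representations are in the list above. By Lemma \ref{L:extremal}, they fall in the same case. In cases (b) and (c), the Langlands datum of $\tau$ determines $\pi$. In case (a), $\tau$ determines the multiset of values of $\lambda(\chi)$ on the coroots of all long roots. The element $\nu^{-1}+1+\nu$ is not a zero divisor in the integral group ring of the characters of $F^\times$. So, by \eqref{E:values}, $\tau$ determines the multiset $\{\chi_1^{\pm1},\chi_2^{\pm1},(\chi_1\chi_2)^{\pm1}\}$. This determines the Weyl orbit of $\chi$, and hence $\pi$.
\end{proof}

\section{Lifts of singular representations}\label{S:sing}

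We first record a semisimplicity statement.

\begin{lemma}\label{L:ss}
Let $\rho$ be a representation of $\mathrm{PGL}_2$ which is supercuspidal or trivial, and let $\pi$ be the irreducible quotient of $I_P(\rho\nu^{1/2})$. Then $\T(\pi)$ is semisimple.
\end{lemma}
\begin{proof}
For $0\leq s<\frac12$, the representation $I_P(\rho\nu^s)$ is irreducible and not singular. So $K_P(\rho\nu^s)$ is irreducible, by Theorem \ref{T:irr}. Let $A_s:K_P(\rho\nu^s)\to K_P(\rho\nu^{-s})$ be the intertwining operator, scaled to be holomorphic and non-zero at $s=\frac12$. The associated hermitian forms are definite for $0<s<\frac12$. Hence the image of $A_{1/2}$ is unitary.

Let $M_s$ be the analogous operator for $G$. The image of $M_{1/2}$ is $\pi$. Apply Proposition \ref{P:jacquet} to the finite-order jets of the families $\rho\nu^{\pm s}$. We see that $\T(M_s)$ is an intertwining operator over $\mathbb C[[s-\frac12]]$, whose constant term has image $\T(\pi)\neq0$. By generic uniqueness of intertwining operators, it equals $A_s$ up to a unit. So $\T(\pi)$ is unitary of finite length.
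\end{proof}

\begin{thm}\label{T:sing}
Let $\pi$ be singular. Then $\T(\pi)$ has finite length and reducible cosocle. If $\pi$ is supercuspidal, then $\T(\pi)$ is a direct sum of two irreducible representations.
\end{thm}
\begin{proof}
By (R1)--(R4) there are five cases. In Cases 2 and 5, and for the non-cuspidal representations in Case 3, finite length follows from Lemma \ref{L:exact}.

\emph{Case 1: $\pi=I_Q(\chi)$ is irreducible.} We may assume that $\chi$ has non-negative real part. By Propositions \ref{P:jacquet} and \ref{P:mini},
\begin{equation}\label{E:split}
\T(I_Q(\chi))=\Ind_{Q_1}^H(\Sigma^+)\oplus\Ind_{Q_1}^H(\Sigma^-),
\end{equation}
where $\Sigma^\pm$ is a twist of $\vartheta(\omega^\pm)$. This proves the assertion.

\emph{Case 2: $\pi\neq\pi_1$ is a constituent of $I_Q(\mu\nu^{1/2})$, with $\mu^2=1$.} By (R2)--(R4), $\pi$ is a quotient of $I_Q(\mu\nu^{\pm1/2})$, and \eqref{E:split} holds for both signs. If $\T(\pi)$ had irreducible cosocle, then one of the two summands would map onto it. By \eqref{E:count} and \eqref{E:countInd}, we would have
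\[
2w_E(\pi)\leq1\ \text{ for every field }E,\qquad 4w_{E_0}(\pi)\leq6 .
\]
This fails for $\pi_r$, since $w_{E_0}(\pi_r)=2$. It also fails for $\pi=\vartheta(\sigma)$, since then $w_E(\pi)=n_E$ for some $E$.

For the next two cases, let $\sigma$ be supercuspidal and let $\pi$ be a summand of $\vartheta(\sigma)|_G$. By (M4), a twist of $\Pi_{N_1}$ has the successive $G\times L_1$-quotients
\[
(\omega_7\otimes\bar\omega_7)_{\SL_2}\twoheadrightarrow\vartheta(\sigma)\otimes\overline{\vartheta(\sigma)} .
\]
Since $\vartheta(\sigma)$ is unitary and self-dual, Frobenius reciprocity gives a non-zero map
\begin{equation}\label{E:tower}
\T(\pi)\to\Ind_{Q_1}^H(\Sigma),
\end{equation}
with $\Sigma$ a twist of $\vartheta(\sigma)$. We show that it is not injective, and that $\T(\pi)$ is semisimple.

\emph{Case 3: $\pi=\vartheta(\sigma)$, with $\sigma\neq\omega^-$ supercuspidal.} We compare $w_E\circ D$ on the two sides of \eqref{E:tower}, using \eqref{E:count} and \eqref{E:countInd}.

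If $g_{E_0}(\sigma)=1$, take $E=E_0$. The two values are $12$ and $6$, so $\T(\pi)$ is reducible. It is semisimple by Lemma \ref{L:ss}.

If $g_{E_0}(\sigma)=0$, then $\pi$ is supercuspidal. Take a field $E$ with $g_E(\sigma)=1$. The two values are $2$ and $1$, so $\T(\pi)$ is reducible. The first value also shows that $\pi$ occurs at most twice in $D\T(\pi)$. By Corollary \ref{C:cusp}, $\T(\pi)$ is a sum of two irreducible representations.

\emph{Case 4: $\pi=\pi_\epsilon$.} By (R4), (R5) and Corollary \ref{C:descent}, $g_E(\FJ(\pi))$ is $1$ for $E=E_0$ and $0$ otherwise. So $\FJ(\pi)$ is $\omega^+$ or $\omega^-$. As $\pi\subset C_c(G)$, it embeds in a sum of copies of $C_c(\Mp_2)$. Hence it is supercuspidal, and $\FJ(\pi)=\omega^-$.

Thus $\pi$ occurs exactly twice in $D\T(\pi)$. By Lemma \ref{L:DInd}, it occurs only once in $D(\Ind_{Q_1}^H\Sigma)$. So \eqref{E:tower} is not injective, and we conclude by Corollary \ref{C:cusp}.

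\emph{Case 5: $\pi=\pi_1$.} By Lemma \ref{L:ss}, it suffices to show that $\T(\pi_1)$ is reducible. We use the $W$-types of the spaces of Iwahori-fixed vectors. Let $\xi$ be the two-dimensional irreducible representation of $W$ which is trivial on the long reflections. Both $1$ and $\xi$ occur in $K_P(\nu^{1/2})$, since each has a vector fixed by the Weyl group of $Q_2$.

We claim that neither occurs in $K_Q(\st\,\nu^{1/2})$. The restriction of $\xi$ to the Weyl group of $L_1$ is $1\oplus\epsilon$, where $\epsilon$ is $-1$ exactly on the short reflections. Each of $1$ and $\epsilon$ occurs once in $X(1,\nu)$, and this module is an extension of $\Tm(\nu^{1/2})$ by the irreducible module $\Tm(\st\,\nu^{1/2})$. The type $1$ lies in $\Tm(\nu^{1/2})$, which is spherical.

The character $\lambda(1,\nu)$ takes the values $\nu,\nu,\nu^{-1}$ on $\alpha_1^\vee,\alpha_2^\vee,\alpha_3^\vee$. By Frobenius reciprocity, $X(1,\nu)$ therefore has a quotient whose Hecke module is one-dimensional of type $\epsilon$. This quotient is not $\Tm(\st\,\nu^{1/2})$. Indeed, the latter is a quotient of $X(\nu,\nu^{-1})$, so it has an exponent with value $\nu^{\pm3}$ on $\alpha_3^\vee$. This proves the claim.

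The constituents of $I_P(\nu^{1/2})$ other than $\pi_1$ all occur in $I_Q(\st\,\nu^{1/2})$; see \cite[Propositions 3.1 and 3.2]{GS23}. By exactness, $\T(\pi_1)$ contains both $1$ and $\xi$.

The exponent of $K_P(\nu^{1/2})$ is $e_1+e_2-e_4$. It is $W$-conjugate to $\frac12(-e_1-e_2-3e_3+e_4)$, which takes the value $1$ on $\alpha_1^\vee,\alpha_3^\vee,\alpha_4^\vee$. So the spherical constituent of $\T(\pi_1)$ occurs in a representation induced from an unramified character of the Levi subgroup of $\{\alpha_1,\alpha_3,\alpha_4\}$. The Weyl group of this Levi subgroup has no fixed vector in $\xi$. Hence the spherical constituent does not contain $\xi$, and $\T(\pi_1)$ is reducible.
\end{proof}

Theorem \ref{A} now follows from Corollary \ref{C:descent}, Proposition \ref{P:howe} and Theorem \ref{T:sing}. The last of these also gives Theorem \ref{B}(ii). For non-tempered singular $\pi$, we have shown that the cosocle of $\Theta(\pi)$ is reducible, but we have not determined its length.

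\appendix
\section{Mini theta for $\GSpin_7$}\label{S:mini}

\subsection{The classical correspondence}\label{subs:GSO}
Let $\mathcal W$ be the Weil representation of the similitude pair $\GL_2\times\GSO(\OO)$. It is compactly induced from the subgroup preserving the symplectic form on $F^2\otimes\OO$. Embed $L_1$ in $\GSO(\OO)$ by the dual of its representation on $N_1/V_H$, and put
\[
\Tm(\rho)=(\mathcal W\otimes\rho)_{\GL_2}.
\]
Twisting $\rho$ by $\mu$ twists $\Tm(\rho)$ by $\mu(\varpi_4)$.

The Jacquet module of $\mathcal W$ for $\GL_2$ consists of functions on the null cone in $\OO$. The origin contributes the exponent $\nu^3$ on the torus of $\SL_2$. The rest is free over the torus, and is induced from the stabilizer of an isotropic line. The group $L_1$ is transitive on isotropic lines, with stabilizer $L_1\cap Q_2$. So we may fix the twist of $\mathcal W$ so that
\[
\Tm(\chi_1\chi_2\times\chi_1)=X(\chi)\qquad\text{for }\chi_2\neq\nu^{-3},
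\]
and in this range there is no higher homology. The argument of Lemma \ref{L:exact} shows that higher homology also vanishes for characters and for twists of $\st$. It vanishes for supercuspidal $\rho$ because $\mathcal W$ is compactly induced from $\SL_2$.

If $\chi_2=\nu^{\pm1}$, then $X(\chi)$ has length two under $\GSO_8$, and its spherical constituent is a twist of the minimal representation \cite{We}. The two constituents are the lifts of a character and of a twist of $\st$. Lifts of supercuspidal representations are irreducible under $\GSO_8$ \cite{MVW}. Since we are in the stable range, these lifts are unitary when $\rho$ is \cite{Li}.

\subsection{Restriction to $L_1$}

\begin{prop}\label{P:mini}
The following hold as representations of $L_1$.
\begin{enumerate}[(i)]
\item If $\rho$ is a character, then $\Tm(\rho)$ is a twist of $\vartheta(\omega^+)\oplus\vartheta(\omega^-)$.
\item If $\chi$ is unitary, then $X(\chi)$ is irreducible and anti-tempered.
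\item If $\rho$ is a unitary discrete series, then $\Tm(\rho)$ is irreducible. It is the Langlands quotient attached to $\rho\boxtimes\rho$ on the Levi subgroup of $\{\alpha_1,\alpha_3\}$, with exponent $e_2+e_3$.
\item If $\rho$ is unitary supercuspidal, then $\Tm(\rho)$ is anti-discrete and determines $\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The minimal representation of $\mathrm{PGSO}_8$ is spherical, and its Satake parameter is invariant under triality. Triality carries the image of $L_1$ to the stabilizer $\SO_7$ of $1\in\OO$. The restriction to that subgroup is $(\omega_7\otimes\omega_1)_{\SL_2}$.

(ii) The Aubert dual of $X(\chi)$ is unitarily induced from a twisted Steinberg representation. If $\chi_2\neq1$, this representation is not fixed by the relative Weyl group, so the induced representation is irreducible. If $\chi_2=1$, we have a twist of $\Ind_{\GL_3}^{\SO_7}(\St_{\GL_3})$. This is irreducible by \cite{Sh}, because the parameter of $\St_{\GL_3}$ is orthogonal.

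(iii) The module $\Tm(\st)$ is a unitary quotient of $X(\chi)$ with $\chi_2=\nu^{-1}$. The latter has a unique irreducible quotient, by Lemma \ref{L:aubert}(i). So $\Tm(\st)$ and its twists are irreducible.

Now let $\rho$ be supercuspidal. Let $R\subset L_1$ be the parabolic subgroup with Levi factor $\mathrm{GSp}_4\times\GL_1$. It stabilizes a maximal isotropic subspace $Y\subset\OO$. Its unipotent radical $N_R$ is the five-dimensional summand of $\wedge^2Y$.

Realize $\mathcal W$ on $C_c(\Hom(F^2,Y^*)\times F^\times)$, where $\GL_2$ acts geometrically. Maps of rank at most one contribute only non-cuspidal representations of $\GL_2$. So $\Tm(\rho)$ is the space of compactly supported sections of a bundle on the non-zero decomposable vectors in $\wedge^2Y^*$. The fiber over a vector with plane $Y_2$ is a fixed twist of $\rho$, viewed as a representation of $\GL(Y_2)$. The group $N_R$ acts through the projection of $\wedge^2Y^*$ to its five-dimensional summand.

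The vectors with non-degenerate plane form a dense $R$-orbit. It maps two-to-one onto an orbit of characters of $N_R$, and the two preimages of a character have planes $Y_2$ and $Y_2^\perp$. The two fibers are inequivalent under $\SL(Y_2)\times\SL(Y_2^\perp)$, and the stabilizer of the character interchanges them. By Mackey theory, the sections supported on this orbit form an irreducible $R$-module, which determines $\rho$. By density, every non-zero $R$-submodule meets this one.

The vectors with Lagrangian plane contribute one more irreducible $R$-module. So $\Tm(\rho)$ is indecomposable and of finite length under $L_1$. Being unitary, it is irreducible.

Finally, the parabolic subgroup of $\{\alpha_1,\alpha_3\}$ in $L_1$ stabilizes an isotropic plane in $\OO$, and has $\delta^{1/2}=|e_2+e_3|^2$. Evaluation at the origin in the corresponding mixed model maps $\Tm(\rho)$ onto the lift $\rho\boxtimes\rho$ of $\rho$ to $\GSO_4$, twisted by $|e_2+e_3|$. So the normalized Jacquet module has the quotient $(\rho\boxtimes\rho)\,|e_2+e_3|^{-1}$. This identifies the Langlands datum.

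(iv) A generic character restricts to an isotropic character of $N_R$, and these correspond to Lagrangian planes. The Siegel unipotent radical of $\mathrm{GSp}_4$ acts trivially on the fiber at such a plane. Hence $\Tm(\rho)$ is not generic, and its standard module is reducible. That module is induced from a supercuspidal representation of a maximal Levi subgroup, with a positive exponent. Its other constituent is therefore a discrete series, and is the Aubert dual of $\Tm(\rho)$.
\end{proof}

\begin{thebibliography}{MVW}

\bibitem[APS]{APS} J. Adams, D. Prasad and G. Savin, \emph{Euler--Poincar\'e characteristic for the oscillator representation}, in Representation theory, number theory, and invariant theory, Progr. Math. 323, 2017.

\bibitem[Au]{Au} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).

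\bibitem[BGS]{BGS} P. Baki\'c, W. T. Gan and G. Savin, \emph{$\SL_3$ dual pairs}, arXiv:2610.30479.

\bibitem[Ga]{Ga} W. T. Gan, \emph{Exceptional Howe correspondences over finite fields}, Compositio Math. 118 (1999).

\bibitem[GG]{GG} W. T. Gan and N. Gurevich, \emph{Nontempered A-packets of $G_2$: liftings from $\widetilde{\SL}_2$}, Amer. J. Math. 128 (2006), 1105--1185.

\bibitem[GGJ]{GGJ} W. T. Gan, N. Gurevich and D. Jiang, \emph{Cubic unipotent Arthur parameters and multiplicities of square integrable automorphic forms}, Invent. Math. 149 (2002).

\bibitem[GS05]{GS05} W. T. Gan and G. Savin, \emph{On minimal representations definitions and properties}, Represent. Theory 9 (2005).

\bibitem[GS23]{GS23} W. T. Gan and G. Savin, \emph{Howe duality and dichotomy for exceptional theta correspondences}, Invent. Math. 232 (2023); arXiv:2102.00372.

\bibitem[GZ]{GZ} R. Gomez and C.-B. Zhu, \emph{Local theta lifting of generalized Whittaker models associated to nilpotent orbits}, Geom. Funct. Anal. 24 (2014).

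\bibitem[HMS]{HMS} J.-S. Huang, K. Magaard and G. Savin, \emph{Unipotent representations of $G_2$ arising from the minimal representation of $D_4^E$}, J. Reine Angew. Math. 500 (1998).

\bibitem[KS]{KS} E. Karasiewicz and G. Savin, \emph{The dual pair $\mathrm{Aut}(C)\times F_4$ ($p$-adic case)}, arXiv:2312.02853.

\bibitem[Li]{Li} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).

\bibitem[LS]{LS} H. Y. Loke and G. Savin, \emph{Duality for spherical representations in exceptional theta correspondences}, arXiv:1705.07145.

\bibitem[MS]{MS} K. Magaard and G. Savin, \emph{Exceptional $\Theta$-correspondences I}, Compositio Math. 107 (1997).

\bibitem[MVW]{MVW} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).

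\bibitem[Mu]{Mu} G. Mui\'c, \emph{The unitary dual of $p$-adic $G_2$}, Duke Math. J. 90 (1997).

\bibitem[RS]{RS} S. Rallis and G. Schiffmann, \emph{Theta correspondences associated to $G_2$}, Amer. J. Math. 111 (1989).

\bibitem[SW]{SW} G. Savin and M. Woodbury, \emph{Matching of Hecke operators for exceptional dual pair correspondences}, J. Number Theory 146 (2015).

\bibitem[Sh]{Sh} F. Shahidi, \emph{Twisted endoscopy and reducibility of induced representations for $p$-adic groups}, Duke Math. J. 66 (1992).

\bibitem[Va]{Va} S. Varma, \emph{On a result of M{\oe}glin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014).

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[We]{We} M. Weissman, \emph{The Fourier--Jacobi map and small representations}, Represent. Theory 7 (2003).

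\end{thebibliography}

\end{document}
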